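# Approximating Mixed Volumes of Many Convex Bodies: A Projected-Precursor Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** The volume of a convex body can be approximated to any relative accuracy in randomized polynomial time. Dyer, Gritzmann and Hufnagel left open whether the same holds for mixed volumes, and for $n$ distinct bodies in $\mathbb R^n$ the best general guarantee we know is a factor $e^n$. We answer the question affirmatively for well-rounded bodies. If each body lies between two concentric balls whose radii have ratio at most $\kappa$, then the mixed volume can be approximated within $1\pm\varepsilon$, from membership oracles, in time polynomial in $n$, $\kappa$ and $1/\varepsilon$. Methodologically, we project Gaussian precursors onto the bodies, which replaces a search over tuples of faces by a smooth density on the sphere. Theoretically, we show that the Alexandrov–Fenchel inequality rules out bottlenecks in this density. Computationally, we sample it by a Metropolis walk and evaluate it by an exchange walk for mixed discriminants. One consequence is an approximation scheme for the number of roots of a broad class of sparse polynomial systems. Polynomial dependence on $\log\kappa$ is not obtained.

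## 1 Introduction

Mixed volumes are the coefficients of the polynomial that gives the volume of a weighted Minkowski sum. In algebraic geometry they count the roots of generic sparse polynomial systems (Bernstein, 1975). In combinatorics they encode permanents and statistics of linear extensions (Stanley, 1981), and in integral geometry they include the intrinsic volumes (Schneider, 2014). Exact evaluation is #P-hard even for boxes, so the practical question is how well they can be approximated.

For ordinary volume, Dyer, Frieze and Kannan (1991) gave a fully polynomial randomized approximation scheme. Dyer, Gritzmann and Hufnagel (1998) extended it to mixed volumes in which one body occupies all but $o(\log n/\log\log n)$ of the $n$ arguments, and left the general case open. Narayanan and Roy (2025) obtained arbitrary accuracy for a bounded number of distinct lattice polytopes with any multiplicities. Neither method is polynomial when all $n$ bodies differ.

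A second line of work allows $n$ distinct bodies at the price of a large error. Barvinok (1997) and Gurvits and Samorodnitsky (2002) obtained factors $n^{O(n)}$, and Gurvits (2009) reduced the factor to $e^n$. Arbitrary accuracy is available for special shapes, most notably axis-parallel boxes, whose mixed volume is a permanent (Jerrum, Sinclair and Vigoda, 2004). That algorithm uses the decomposition of a box into a sum of segments. A general convex body has no such decomposition, and a simplex has no nontrivial Minkowski summands at all.

Our projection step has a precedent in Bayesian computation. Xu and Duan (2023) and Xu and Hu (2026) generate random points on the faces of a polyhedron by projecting a continuous *precursor* onto it. Xu and Hu use the faces to represent exact ties among regression coefficients. Their sampler moves the precursor and applies a deterministic map inside each density evaluation, so it never searches over faces. Mixed volumes pose a similar difficulty, since for polytopes they are sums over exponentially many compatible tuples of faces.

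We use such a projection within a smoothing of all $n$ bodies at once, with precursors centered on a common direction, and make three contributions. First, we write the mixed volume, up to a controlled error, as the integral of a smooth density on that direction. Second, we prove that this density has a polynomial Poincaré constant, although it need not be unimodal and can vary by exponential factors. Third, we obtain an approximation scheme for any number of distinct well-rounded bodies. To our knowledge, the best previous factor for this class was $e^n$.

Two other ingredients have earlier sources. Reading the Alexandrov–Fenchel inequality as a spectral gap goes back to Hilbert and Alexandrov; see Shenfeld and van Handel (2019), Kolesnikov and Milman (2022), and the application to polytope graphs by Narayanan, Shah and Srivastava (2022). Our subroutine for mixed discriminants uses defect states in the manner of Jerrum, Sinclair and Vigoda. Its analysis adapts, from memory, a transport argument for common bases of two matroids (OpenAI, 2026). We prove it in full but claim no priority for it.

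Section 2 constructs the density, and Section 3 states the guarantees. Section 4 gives the algorithm, Section 5 treats three examples, and Section 6 discusses what remains open. All proofs are in the Supplementary Materials.

## 2 A Projected-Precursor Representation

### 2.1 Mixed volumes and mixed discriminants

Let $\mathbb B$ and $\mathbb S$ be the unit ball and sphere of $\mathbb R^n$, with $n\ge3$. The mixed volume $V(K_1,\dots,K_n)$ is $1/n!$ times the coefficient of $\lambda_1\cdots\lambda_n$ in $\operatorname{vol}(\sum_i\lambda_iK_i)$. It is symmetric, monotone, translation invariant and Minkowski linear in each argument. The Alexandrov–Fenchel inequality states that
$$V(K,L,K_3,\dots,K_n)^2\ge V(K,K,K_3,\dots,K_n)\,V(L,L,K_3,\dots,K_n).\tag{1}$$

For symmetric $m\times m$ matrices, let $D(A_1,\dots,A_m)$ be the coefficient of $x_1\cdots x_m$ in $\det(\sum_i x_iA_i)$. This mixed discriminant is symmetric and multilinear, and
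$$D(v_1v_1^\top,\dots,v_mv_m^\top)=\det(v_1,\dots,v_m)^2.$$
Hence it is nonnegative and monotone on positive semidefinite matrices.

For a smooth, positively 1-homogeneous function $h$ and $u\in\mathbb S$, let $H_h(u)$ be the restriction of the Hessian $\nabla^2h(u)$ to $u^\perp$. Equivalently, $H_h=\nabla^2_{\mathbb S}h+hI$. If bodies $L_i$ have smooth support functions $h_i$ with $H_i:=H_{h_i}\succ0$, then
$$V(L_1,\dots,L_n)=\frac1{n!}\int_{\mathbb S}h_1\,D(H_2,\dots,H_n)\,du.\tag{2}$$
For these facts see Schneider (2014, Chapters 5 and 7) or Shenfeld and van Handel (2019).

### 2.2 Many distinct bodies and exponential rarity

A natural estimator samples from $\sum_i\lambda_iK_i$ and measures the share of volume belonging to the desired coefficient. This share is exponentially small even when all the bodies coincide, because
$$\frac{n!\,\lambda_1\cdots\lambda_n}{(\lambda_1+\dots+\lambda_n)^n}\le\frac{n!}{n^n}.$$

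Formula (2) isolates the desired coefficient, but it cannot be used directly. For polytopes its integrand degenerates into point masses at the facet normals of a Minkowski sum, and a continuous walk cannot move among them. We need a smooth object that still records the faces.

### 2.3 The projection step

Suppose $\mathbb B\subseteq K\subseteq\kappa\mathbb B$, and let $P_K$ be Euclidean projection onto $K$. Fix $\gamma\in(0,1)$ and put $\tau=\kappa^2/\gamma$ and $\eta=\gamma/(\kappa\sqrt n)$. Define
$$\psi_K(z)=\max_{x\in K}\big\{\langle z,x\rangle+r(x)|z|\big\},\qquad r(x)=\frac{2\kappa^2-|x|^2}{2\tau}.\tag{3}$$
Completing the square shows that the maximizer is the projected precursor
$$x=P_K(\tau z/|z|).$$

If $K$ is a polytope and $x$ lies in the relative interior of a face $F$, then for almost every unit $z$,
$$H_{\psi_K}(z)=\big(\tau\,\Pi_F+r(x)I\big)\big|_{z^\perp},$$
where $\Pi_F$ projects orthogonally onto the directions of $F$. Thus the curvature of $\psi_K$ reports the face on which the precursor lands, and $r(x)$ keeps that curvature away from zero.

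We now make the precursor Gaussian. For $g\sim\mathcal N(0,I_n)$, set
$$h_i(u)=\mathbb E\,\psi_{K_i}(u+\eta|u|g).\tag{4}$$
This averaging is a standard regularization of support functions (Schneider, 2014, Section 3.4). We will see that $h_i$ is the support function of a body $L_i$ close to $K_i$.

### 2.4 The precursor density

The common center $u$ of the precursors receives the unnormalized density
$$\rho(u)=h_1(u)\,D\big(H_2(u),\dots,H_n(u)\big),\qquad u\in\mathbb S.\tag{5}$$
By (2), its total mass is $n!\,V(L_1,\dots,L_n)$. The mixed discriminant weighs the faces reached from $u$ by how transversal they are. The bodies enter only through their projection maps.

## 3 Theory

We first name the smoothness that the construction provides.

**Definition 1.** A convex, positively 1-homogeneous function $h$, smooth away from the origin, is *$\Lambda$-regular* if

- $1\le h\le\Lambda$ on $\mathbb S$;
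- $\Lambda^{-1}I\preceq H_h\preceq\Lambda I$ on $\mathbb S$;
- its third derivative has operator norm at most $\Lambda$ on $\{1/2\le|u|\le2\}$.

**Remark 1.** Convex combinations of $\Lambda$-regular functions are $\Lambda$-regular. The Euclidean norm is $\Lambda$-regular once $\Lambda$ exceeds an absolute constant. A $\Lambda$-regular function is sublinear, and hence $\Lambda$-Lipschitz.

**Assumption 1.** The convex bodies $K_1,\dots,K_n\subset\mathbb R^n$ are given by membership oracles. We also know points $c_i$, radii $r_i>0$ and a number $\kappa$ such that
$$c_i+r_i\mathbb B\subseteq K_i\subseteq c_i+\kappa r_i\mathbb B.$$

By translation invariance and homogeneity, we take $c_i=0$ and $r_i=1$. Running time counts oracle calls, real arithmetic operations including elementary functions, and draws of uniform or Gaussian variables. The letter $C$ denotes sufficiently large absolute constants.

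**Theorem 1 (Approximation of mixed volumes).** *Under Assumption 1, for every $\varepsilon\in(0,1)$, Algorithm 1 runs in time polynomial in $n$, $\kappa$ and $1/\varep$, and its output $\widehat V$ satisfies*
$$\Pr\Big[\,\big|\widehat V-V(K_1,\dots,K_n)\big|\le\varepsilon\,V(K_1,\dots,K_n)\Big]\ge\tfrac34 .$$

Taking a median of independent runs reduces the failure probability in the usual way. The theorem rests on three results: the projection step is accurate, its density can be sampled, and that density can be evaluated.

**Proposition 1 (Regularization).** *The functions (4) are $\Lambda$-regular with $\Lambda=(n\kappa/\gamma)^C$. They are support functions of bodies $L_i$ with $K_i\subseteq L_i\subseteq(1+3\gamma)K_i$. For $u\in\mathbb S$ and $\xi\in(0,1)$, both $h_i(u)$ and $H_i(u)$ can be estimated within $\xi$, in absolute value and operator norm respectively, with probability $1-\xi$ and in time polynomial in $\Lambda$ and $1/\xi$.*

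**Theorem 2 (Absence of bottlenecks).** *Let $h_1,\dots,h_n$ be $\Lambda$-regular, and let $\nu$ be the probability measure on $\mathbb S$ proportional to (5).*

1. *Every Lipschitz function $f$ satisfies $\operatorname{Var}_\nu f\le\Lambda^4\int|\nabla f|^2\,d\nu$.*
2. *The function $\log\rho$ is $3n\Lambda^2$-Lipschitz for geodesic distance.*
3. *The lazy Metropolis walk for $\nu$, with proposals uniform in the cap of geodesic radius $\delta=1/(3n\Lambda^2)$, has spectral gap at least $1/(400n^4\Lambda^8)$.*

**Proposition 2 (Mixed discriminants).** *Let $A_1,\dots,A_m$ be symmetric $m\times m$ matrices with $I\preceq A_i\preceq\beta I$. Then $D(A_1,\dots,A_m)$ can be estimated with relative error $\xi$ and probability $1-\xi$, in time polynomial in $m$, $\beta$ and $1/\xi$.*

Sections S1.1–S1.3 prove these three results, and Section S1.4 deduces Theorem 1.

Theorem 2 is the reason the method works for many bodies. Comparing each $H_i$ with the identity would lose a factor $\Lambda^2$ per body, and hence an exponential factor overall. Inequality (1) handles $n-2$ of the bodies without any loss, so only two need to be compared with a ball.

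## 4 Computation

### 4.1 Annealed sampling

We interpolate from balls to the bodies $L_i$. Let $J=\lceil n\Lambda^2\rceil$. For $0\le j\le J$, let $\rho_j$ be the density (5) formed from the functions
$$(1-j/J)\,|u|+(j/J)\,h_i(u).$$
Then $\rho_0$ is constant and $\rho_J=\rho$.

> **Algorithm 1: Mixed volume by projected precursors**
>
> **Step 1: Parameters.** Set $\gamma=\varepsilon/(30n)$ and take $\Lambda$ from Proposition 1. Set
> $$R=\lceil CJ^2\varepsilon^{-2}\log J\rceil,\qquad \ell=\lceil Cn^4\Lambda^8(J+\log R)\rceil,\qquad \xi=\frac{\varepsilon}{CJR\ell}.$$
>
> **Step 2: Sampling.** For each $j=0,\dots,J-1$, run $R$ independent copies of the walk of Theorem 2 with target $\rho_j$. Start each copy uniformly on $\mathbb S$ and stop after $\ell$ steps. Let $\widehat q_j$ be the average of $\rho_{j+1}/\rho_j$ over the $R$ endpoints. Evaluate all densities to relative error $\xi$ as in Section 4.2.
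>
> **Step 3: Output.** Return $\widehat V=\operatorname{vol}(\mathbb B)\prod_{j<J}\widehat q_j$.

### 4.2 Evaluating the density

Given $u$, draw Gaussian precursors near $u$, project them onto each body, and average (3). Finite differences of these averages estimate the curvature matrices. Proposition 2 then estimates their mixed discriminant. As in the sampler of Xu and Hu, the deterministic map sits inside the density evaluation and the outer chain moves only a continuous variable.

## 5 Examples

### 5.1 Roots of sparse polynomial systems

Consider $n$ polynomials in $n$ variables with prescribed monomials and generic coefficients. By Bernstein (1975), the number of roots in $(\mathbb C\setminus\{0\})^n$ is $n!$ times the mixed volume of their Newton polytopes.

Suppose every polynomial has degree at most $d$ and contains a constant term and a pure power of each variable. Its other monomials are arbitrary. Each Newton polytope then lies between $\Delta$ and $d\Delta$, where $\Delta$ is the standard simplex. Since $\Delta$ has inradius at least $1/(2n)$ and diameter $\sqrt2$, Assumption 1 holds with $\kappa=3nd$. Membership is a linear program.

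The number of roots can therefore be approximated within $1\pm\varepsilon$ in time polynomial in $n$, $d$, the number of monomials and $1/\varepsilon$.

### 5.2 Bodies of comparable shape

The bodies need only be well-rounded relative to one another. Suppose each $K_i$ contains a translate of $s_iK_1$ and is contained in a translate of $\kappa_*s_iK_1$, for unknown $s_i>0$.

Put $b=(n+1)\sqrt n$. The ellipsoid method finds an ellipsoid $E_i\subseteq K_i$ whose dilation by $b$ about its center contains $K_i$ (Grötschel, Lovász and Schrijver, 1988, Section 4.6). Its cost is polynomial in $n$ and $\log\kappa$. Apply a linear map that makes $E_1$ a unit ball, which multiplies the mixed volume by the absolute value of its determinant. All half-widths of $E_i$ now lie between $s_i/b$ and $b\kappa_*s_i$, so Assumption 1 holds with ratio $b^3\kappa_*$.

The total time is polynomial in $n$, $\kappa_*$, $\log\kappa$ and $1/\varepsilon$.

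### 5.3 Boxes and the need for approximation

Assumption 1 does not make exact evaluation easy. The boxes $\prod_j[0,a_{ij}]$ have mixed volume $\operatorname{per}(a_{ij})/n!$, and side lengths in $[1,3]$ give $\kappa=3\sqrt n$. For a zero-one matrix $A$, the polynomial $\operatorname{per}(A+t\mathbf 1\mathbf 1^\top)$ is determined by $n+1$ values with $t\in[1,2]$. Exact evaluation thus remains #P-hard (Valiant, 1979).

Randomness is also necessary in the oracle model. The lower bound of Elekes (1986) for deterministic volume estimation applies to bodies between $n^{-1/2}\mathbb B$ and $\mathbb B$.

## 6 Discussion

Projecting a continuous precursor turns a sum over tuples of faces into a smooth sampling problem, and the Alexandrov–Fenchel inequality makes that problem tractable. For well-rounded bodies, this improves the approximation factor from $e^n$ to $1+\varepsilon$, with no restriction on the number of distinct bodies.

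The unrestricted question of Dyer, Gritzmann and Hufnagel is not settled here. Our running time is polynomial in $\kappa$, whereas a full solution would be polynomial in $\log\kappa$. In particular, we do not cover lower-dimensional bodies, or bodies that are exponentially thin in different directions. Such inputs make the density vary on many scales, and Theorem 2 then gives no useful bound. The methods of Narayanan and Roy and of Jerrum, Sinclair and Vigoda do allow such inputs within their respective classes. Finally, our polynomial exponents are large, and we have not implemented the algorithm.

## References

Barvinok, A. (1997). Computing mixed discriminants, mixed volumes, and permanents. *Discrete Comput. Geom.* 18, 205–237.

Bernstein, D. N. (1975). The number of roots of a system of equations. *Funct. Anal. Appl.* 9, 183–185.

Dyer, M., Frieze, A. and Kannan, R. (1991). A random polynomial-time algorithm for approximating the volume of convex bodies. *J. ACM* 38, 1–17.

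Dyer, M., Gritzmann, P. and Hufnagel, A. (1998). On the complexity of computing mixed volumes. *SIAM J. Comput.* 27, 356–400.

Elekes, G. (1986). A geometric inequality and the complexity of computing volume. *Discrete Comput. Geom.* 1, 289–292.

Grötschel, M., Lovász, L. and Schrijver, A. (1988). *Geometric Algorithms and Combinatorial Optimization.* Springer.

Gurvits, L. (2009). A polynomial-time algorithm to approximate the mixed volume within a simply exponential factor. *Discrete Comput. Geom.* 41, 533–555.

Gurvits, L. and Samorodnitsky, A. (2002). A deterministic algorithm for approximating the mixed discriminant and mixed volume, and a combinatorial corollary. *Discrete Comput. Geom.* 27, 531–550.

Jerrum, M., Sinclair, A. and Vigoda, E. (2004). A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. *J. ACM* 51, 671–697.

Kolesnikov, A. and Milman, E. (2022). Local $L^p$-Brunn–Minkowski inequalities for $p<1$. *Mem. Amer. Math. Soc.* 277.

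Lieb, E. and Sokal, A. (1981). A general Lee–Yang theorem for one-component and multicomponent ferromagnets. *Comm. Math. Phys.* 80, 153–179.

Narayanan, H. and Roy, S. (2025). Approximating mixed volumes to arbitrary accuracy. Preprint.

Narayanan, H., Shah, R. and Srivastava, N. (2022). A spectral approach to polytope diameter. *Proc. ITCS.*

OpenAI (2026). Preprint on approximate counting of common bases of two matroids. Cited from memory.

Schneider, R. (2014). *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed. Cambridge University Press.

Shenfeld, Y. and van Handel, R. (2019). Mixed volumes and the Bochner method. *Proc. Amer. Math. Soc.* 147, 5385–5402.

Stanley, R. (1981). Two combinatorial applications of the Aleksandrov–Fenchel inequalities. *J. Combin. Theory Ser. A* 31, 56–65.

Valiant, L. (1979). The complexity of computing the permanent. *Theoret. Comput. Sci.* 8, 189–201.

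Xu, M. and Duan, L. L. (2023). Bayesian inference with the $\ell_1$-ball prior: solving combinatorial problems with exact zeros. *J. R. Stat. Soc. Ser. B* 85.

Xu, M. and Hu, G. (2026). Learning collapsed patterns in compositional data: a Bayesian heterogeneous relative-shift approach. arXiv:2606.07373.

## Supplementary Materials

### S1.1 Proof of Proposition 1

Drop the index $i$, and let $h_K$ be the support function of $K$.

**Approximation.** On $K$ we have $\gamma/2\le r(x)\le\gamma$. Hence $\psi_K-\frac\gamma2|\cdot|$ is a maximum of sublinear functions, $\psi_K$ is $2\kappa$-Lipschitz, and
$$h_K\le\psi_K\le h_K+\gamma|\cdot|.$$

Let $G$ be a standard Gaussian $n\times n$ matrix. Since $Gu$ has the law of $|u|g$,
$$h(u)=\mathbb E\,\psi_K\big((I+\eta G)u\big).$$
So $h$ is sublinear and is the support function of a body $L$. Jensen's inequality and the Lipschitz bound give
$$h_K(u)\le h(u)\le h_K(u)+(\gamma+2\kappa\eta\sqrt n)|u|\le(1+3\gamma)h_K(u),$$
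where the last step uses $h_K(u)\ge|u|$. This proves the inclusions.

**Regularity.** By rotation invariance and Jensen's inequality, $\mathbb E|(I+\eta G)u|=c|u|$ for some $c\ge1$. Thus $h-\frac{c\gamma}2|\cdot|$ is convex, which gives $H_h\succeq\frac\gamma2I$ once smoothness is known.

Write $h(u)=\int\psi_K(z)p_u(z)\,dz$, where
$$\log p_u(z)=\text{const}-n\log|u|-\frac{|z-u|^2}{2\eta^2|u|^2}.$$
Differentiation under the integral shows that $h$ is smooth away from the origin. For $1/2\le|u|\le2$, the $u$-derivatives of $\log p_u$ of orders one to three have norm at most
$$C\big(n+(1+|z-u|^2)/\eta^2\big).$$
Also $|\psi_K(z)|\le2\kappa|z|$. Taking Gaussian moments bounds $h$ and its first three derivatives by $(n\kappa/\gamma)^C$.

**Evaluation.** Computing (3) means maximizing a concave quadratic over $K$. With a membership oracle and known inner and outer balls, this can be done to accuracy $\omega$ in time polynomial in $n$ and $\log(\Lambda/\omega)$ (Grötschel, Lovász and Schrijver, 1988, Section 4.3).

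For $|u|\le2$, the random variable in (4) has second moment $O(\kappa^2)$. A median of sample means therefore estimates $h(u)$ to any inverse-polynomial accuracy and failure probability in polynomial time.

Take second differences of step $\omega=\xi/(Cn\Lambda)$ in an orthonormal basis of $u^\perp$, using values accurate to $\omega^3$. The third-derivative bound makes the error in each entry $O(\Lambda\omega)$. The operator-norm error is then at most $\xi$. ∎

### S1.2 Proof of Theorem 2

**Part 1.** Put $h=h_2$. Define a symmetric matrix $W(u)$ on $u^\perp$ by
$$\operatorname{tr}(WM)=D(M,H_3,\dots,H_n)\quad\text{for all symmetric }M.$$
Nonnegativity of mixed discriminants gives $W\succeq0$. For smooth functions $p,q$ on $\mathbb S$, extended 1-homogeneously, let
$$\mathcal Q(p,q)=\int p\,\operatorname{tr}(WH_q)\,du.$$

For large $a$, both $p+ah$ and $q+ah$ are support functions of smooth bodies with positive curvature. By (2) and bilinearity, $\mathcal Q$ is symmetric. Applying (1) to $p+ah$ and $h$ shows that
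$$\mathcal Q(p,h)=0\quad\Longrightarrow\quad\mathcal Q(p,p)\le0.\tag{S1}$$

For smooth $f$, the product rule on the sphere gives
$$H_{hf^2}=2fH_{hf}-f^2H_h+2h\,\nabla f\,\nabla f^\top.$$
Multiply by $hW$, take traces and integrate. Let $d\mu=h\operatorname{tr}(WH_h)\,du$. By symmetry, the left side becomes $\mathcal Q(h,hf^2)=\int f^2\,d\mu$. Rearranging,
$$\mathcal Q(hf,hf)=\int f^2\,d\mu-\int h^2\,\nabla f^\top W\,\nabla f\,du.$$

Suppose $\int f\,d\mu=0$. Then $\mathcal Q(hf,h)=0$, so (S1) yields
$$\int f^2\,d\mu\le\int h^2|\nabla f|^2\operatorname{tr}W\,du\le\Lambda^2\int|\nabla f|^2\,d\mu.$$
The last step uses $\operatorname{tr}W\le\Lambda\operatorname{tr}(WH_h)$ and $h\le\Lambda$.

Finally, $\rho\,du=(h_1/h_2)\,d\mu$ with $\Lambda^{-1}\le h_1/h_2\le\Lambda$. Changing measure on both sides gives
$$\int f^2\rho\,du\le\Lambda^4\int|\nabla f|^2\rho\,du.$$
A variance is at most the mean square about any constant, so Part 1 follows for smooth $f$. Approximation extends it to Lipschitz $f$.

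**Part 2.** Let $u,v$ have geodesic distance $\theta$. Choose a rotation $O$ with $Ou=v$ and $\|O-I\|\le\theta$. The Hessian $\nabla^2h_i(u)$ annihilates $u$ and has norm at most $\Lambda$, and likewise at $v$. With the third-derivative bound,
$$\|O^\top\nabla^2h_i(v)O-\nabla^2h_i(u)\|\le3\Lambda\theta.$$
Hence $O^\top H_i(v)O\preceq(1+3\Lambda^2\theta)H_i(u)$ on $u^\perp$. Also $h_1(v)\le(1+\Lambda\theta)h_1(u)$. Monotonicity and orthogonal invariance of $D$ give
$$\rho(v)\le e^{3n\Lambda^2\theta}\rho(u).$$

**Part 3.** Let $a(s)$ be the area of a cap of radius $s$. Concavity of the sine gives $a(s)\ge(s/\delta)^{n-1}a(\delta)$ for $s\le\delta$. Therefore
$$N:=\int\big(\delta-\theta(u,v)\big)_+\,dv=\int_0^\delta a(s)\,ds\ge\frac{\delta\,a(\delta)}n.$$

For bounded $f$, define
$$F(u)=\frac1N\int\big(\delta-\theta(u,v)\big)_+f(v)\,dv.$$
Let $e(u)^2$ be the average of $(f(v)-f(u))^2$ over the cap of radius $\delta$ at $u$. The kernel integrates to one for every $u$, so we may subtract $f(u)$ from the integrand both before and after differentiating. This gives
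$$|F(u)-f(u)|\le n\,e(u),\qquad|\nabla F(u)|\le\frac n\delta\,e(u).$$
By Part 1,
$$\operatorname{Var}_\nu f\le2\operatorname{Var}_\nu F+2\int(F-f)^2\,d\nu\le\frac{4n^2\Lambda^4}{\delta^2}\int e(u)^2\,d\nu.$$

By Part 2, each proposal is accepted with probability at least $\exp(-1)$. The Dirichlet form of the lazy walk is therefore at least $\frac14\exp(-1)\int e(u)^2\,d\nu$. Substituting $\delta=1/(3n\Lambda^2)$ gives the stated gap. ∎

### S1.3 Proof of Proposition 2

We begin with a signature property, using the operator of Lieb and Sokal (1981).

**Lemma S1.** *Let $M_1,\dots,M_{m+2}$ be positive semidefinite $m\times m$ matrices. Set $N_{jj}=0$ and $N_{jk}=D(M_l:l\ne j,k)$ for $j\ne k$. Then $N$ has at most one positive eigenvalue.*

*Proof.* By continuity, assume that all $M_j$ are positive definite. Call a polynomial *stable* if it has no zero at which all variables have positive imaginary part. The polynomial $p(x)=\det(\sum_j x_jM_j)$ is stable.

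If $q$ is stable, factoring it in $x_j$ shows that $\operatorname{Im}(\partial_jq/q)\le0$ on that domain. Hence $(\partial_j-y_j)q$ is stable in the old variables together with a new variable $y_j$. Apply this for every $j$ and let $x\to0$. By Hurwitz's theorem, the nonzero polynomial
$$\prod_j(\partial_j-y_j)\,p\,\Big|_{x=0}=\tfrac12\,y^\top Ny$$
is stable.

For real $y$, the quadratic $t\mapsto(y+t\mathbf 1)^\top N(y+t\mathbf 1)$ therefore has only real roots. Its leading coefficient is positive, so $y^\top Ny\le0$ on the hyperplane $y^\top N\mathbf 1=0$. ∎

Now factor $A_i=\sum_{a\in B_i}v_av_a^\top$, where $B_1,\dots,B_m$ are disjoint blocks of $m$ indices each. Give an $m$-set $S$ of indices the weight
$$w(S)=\det(v_a:a\in S)^2.$$
Let $\Omega_0$ consist of the transversals, which meet every block once. Let $\Omega_1$ consist of the $m$-sets that meet exactly $m-1$ blocks, and put $\Omega=\Omega_0\cup\Omega_1$. By multilinearity,
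$$z:=w(\Omega_0)=D(A_1,\dots,A_m).$$

Join two members of $\Omega$ by an edge if they differ by one exchange, and set
$$\mathcal E(f)=\sum_{\text{edges }\{S,S'\}}\min\{w(S),w(S')\}\,\big(f(S)-f(S')\big)^2.$$
Write $\operatorname{Var}_0$ for variance under the law $w/z$ on $\Omega_0$.

**Lemma S2.** *Every $f:\Omega\to\mathbb R$ satisfies $z\operatorname{Var}_0f\le m\beta\,\mathcal E(f)$.*

*Proof.* Both sides are continuous in the vectors. After an arbitrarily small perturbation of the vectors and of $\beta$, we may assume that all weights are positive and that $A_k\preceq\beta A_s$ for all $k,s$.

For $|U|=t$, define
$$Z_t(U)=\sum_Yw(U\cup Y),\qquad F_t(U)=\sum_Yw(U\cup Y)f(U\cup Y),$$
where $Y$ ranges over transversals of $B_{t+1},\dots,B_m$. For $|U|=t-1$ and $k>t$, define $Z_t^k(U)$ in the same way as $Z_t$, except that $Y$ takes two elements from $B_k$.

Revealing the blocks in order decomposes the variance as
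$$z\operatorname{Var}_0f=\sum_{s=1}^m\sum_\sigma\sum_{\{e,e'\}\subseteq B_s}\frac{z_ez_{e'}}{z_\sigma}\,\Delta^2.\tag{S2}$$
Here $\sigma$ ranges over transversals of $B_1,\dots,B_{s-1}$, and
$$z_\sigma=Z_{s-1}(\sigma),\qquad z_e=Z_s(\sigma+e),\qquad\Delta=\frac{F_s(\sigma+e)}{z_e}-\frac{F_s(\sigma+e')}{z_{e'}}.$$
Fix one term of (S2).

*Step 1: a tree of balanced coefficients.* The root, at depth $s$, is $T_0=\sigma+e+e'$. A node $T$ at depth $t<m$ has children $T+a$ for $a\in B_{t+1}$. Each node carries coefficients $(c_x)_{x\in T}$ satisfying
$$\sum_{x\in T}c_xZ_t(T-x)=0.\tag{S3}$$
At the root, take $c_{e'}=1/z_e$, $c_e=-1/z_{e'}$ and $c_x=0$ on $\sigma$. A child $T+a$ inherits the coefficients of $T$ and receives
$$c_a=-\frac1{Z_{t+1}(T)}\sum_{x\in T}c_xZ_{t+1}(T+a-x).$$
This preserves (S3). Summing over the children and using (S3) at $T$ gives
$$\sum_{a\in B_{t+1}}c_a=0.\tag{S4}$$

Consequently, $\sum_xc_xF_t(T-x)$ equals the sum of the corresponding quantities at the children of $T$. Indeed, the only new terms are $c_aF_{t+1}(T)$, and they cancel by (S4). At the root this quantity is $\Delta$, so
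$$\Delta=\sum_{\text{leaves }T}\ \sum_{x\in T}c_x\,w(T-x)f(T-x).$$

At each leaf, let $T-x_T$ be the heaviest of the sets $T-x$. By (S3), we may subtract $f(T-x_T)$ from every value of $f$ at that leaf. The Cauchy–Schwarz inequality then gives
$$\Delta^2\le\mathcal R\,\mathcal E_{\sigma,e,e'}(f),\qquad\mathcal R=\sum_{\text{leaves }T}\ \sum_{x\in T}c_x^2\,w(T-x).\tag{S5}$$
Here $\mathcal E_{\sigma,e,e'}$ is the part of $\mathcal E$ carried by edges whose two endpoints have a leaf as their union. That union determines $s$, $\sigma$ and $\{e,e'\}$. Different terms of (S2) therefore use disjoint edges.

Grouping the terms of $\mathcal R$ by the node at which each coefficient was created,
$$\mathcal R=\frac1{z_e}+\frac1{z_{e'}}+\sum_{t=s}^{m-1}\ \sum_{T\text{ at depth }t}Z_{t+1}(T)\sum_{a\in B_{t+1}}c_a^2.\tag{S6}$$

*Step 2: the cost at one node.* For $T$ at depth $t$ and $k>t$, put
$$Q_k(T)=-\sum_{x\ne y\in T}c_xc_y\,Z_t^k(T-x-y),$$
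where the sum is over ordered pairs. We claim that
$$Z_{t+1}(T)\sum_ac_a^2\le Q_{t+1}(T).\tag{S7}$$

Fix $a\in B_{t+1}$. Apply Lemma S1 to the $m+2$ matrices
$$v_xv_x^\top\ (x\in T),\qquad M=v_av_a^\top,\qquad M'=A_{t+1}-M,\qquad A_{t+2},\dots,A_m.$$
Write $\zeta=Z_{t+1}(T)>0$. The definition of $c_a$ and (S3) give
$$N_{MM'}=\zeta,\qquad\sum_xc_xN_{xM'}=-\zeta c_a,\qquad\sum_xc_xN_{xM}=\zeta c_a.$$

Let $\mathbf e_M,\mathbf e_{M'}$ be coordinate vectors, and extend $c=(c_x)_{x\in T}$ by zeros. Set
$$y_0=\mathbf e_M+\mathbf e_{M'},\qquad y_1=c+c_a(\mathbf e_M-\mathbf e_{M'}).$$
Then $y_0^\top Ny_0=2\zeta>0$ and $y_1^\top Ny_0=0$. Lemma S1 implies
$$0\ge y_1^\top Ny_1=\sum_{x\ne y\in T}c_xc_yN_{xy}+2\zeta c_a^2.$$
As $a$ ranges over $B_{t+1}$, the entries $N_{xy}$ sum to $2Z_t^{t+1}(T-x-y)$. Summing the last inequality over $a$ proves (S7).

*Step 3: summing the costs.* For $k>t+1$, equation (S4) gives
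$$\sum_aQ_k(T+a)=Q_k(T)-2\Big(\sum_ac_a\Big)\sum_{x\in T}c_xZ_{t+1}^k(T-x)=Q_k(T).$$
The sum of $Q_k$ over all nodes at depth $k-1$ is therefore
$$Q_k(T_0)=\frac{2Z_s^k(\sigma)}{z_ez_{e'}}.$$

The quantity $2Z_s^k(\sigma)$ is the mixed discriminant defining $z_\sigma$, with $A_s$ replaced by a second copy of $A_k$. It is thus at most $\beta z_\sigma$. Since $z_e+z_{e'}\le z_\sigma$, equations (S6) and (S7) give
$$\mathcal R\le\frac{m\beta\,z_\sigma}{z_ez_{e'}}.$$
Insert this in (S5) and sum in (S2). ∎

**Mixing.** Suppose $S\in\Omega_1$ misses $B_i$ and meets $B_j$ twice, and pick $a\in S\cap B_j$. There is a cofactor vector $\chi$ with $w(S-a+b)=\langle\chi,v_b\rangle^2$. Hence
$$\sum_{b\in B_i}w(S-a+b)=\chi^\top A_i\chi\ge\beta^{-1}\chi^\top A_j\chi\ge\beta^{-1}w(S).$$
So $S$ has a neighbor $S^*\in\Omega_0$ with $w(S^*)\ge w(S)/(m\beta)$. Each transversal has at most $m^3$ neighbors, and therefore $w(\Omega_1)\le m^4\beta z$.

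Let $\bar f$ be the weighted mean of $f$ on $\Omega_0$. Comparing $f(S)$ with $f(S^*)$ and applying Lemma S2,
$$\sum_{S\in\Omega}w(S)\big(f(S)-\bar f\big)^2\le(1+2m^4\beta)\,z\operatorname{Var}_0f+2m\beta\,\mathcal E(f)\le5m^5\beta^2\,\mathcal E(f).$$

Consider the lazy Metropolis chain on the positive-weight members of $\Omega$ that proposes each exchange with probability $m^{-3}$. By the last display, its spectral gap is at least $1/(10m^8\beta^2)$.

Start it from a greedy transversal, choosing in each block the vector farthest from the span of the earlier choices. Since $A_i\succeq I$, each squared distance is at least $1/m$, so the starting weight is at least $m^{-m}$. Also
$$w(\Omega)\le(1+m^4\beta)\,\beta^m\,m!.$$
The chain therefore mixes in polynomial time. Keeping only the runs that end in $\Omega_0$ gives approximate samples from $w/z$ at polynomial cost.

**Counting.** Under $w/z$, the probability of selecting $a\in B_1$ is
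$$p_a=\frac{|v_a|^2\,D(A_2',\dots,A_m')}{z},$$
where $A_i'$ is the compression of $A_i$ to $v_a^\perp$. These compressions again lie between $I$ and $\beta I$.

Estimate all $p_a$ within $\xi/(10m^2)$, with failure probability at most $\xi/m$, and choose the index with the largest estimate. That index has $p_a\ge1/(2m)$, so its estimate has relative error at most $\xi/(5m)$. Now recurse on $A_2',\dots,A_m'$, keeping the same error and failure tolerances at every level. There are at most $m$ levels, so the total relative error and failure probability are both at most $\xi$. ∎

### S1.4 Proof of Theorem 1

**Exact density values.** By Remark 1, all the interpolated functions are $\Lambda$-regular. Between consecutive levels, each support function and each curvature matrix changes by a factor of at most $1+\Lambda^2/J$ in either direction. Hence
$$e^{-1}\le\rho_{j+1}/\rho_j\le e.$$

Let $\nu_j$ be the probability measure proportional to $\rho_j$, and put $q_j=\mathbb E_{\nu_j}(\rho_{j+1}/\rho_j)$. The product of the $q_j$ telescopes, so (2) gives
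$$V(L_1,\dots,L_n)=\operatorname{vol}(\mathbb B)\prod_{j<J}q_j.$$

The uniform starting law has density at most $e^{2J}$ with respect to $\nu_j$. By Theorem 2, each endpoint in Step 2 is within total variation distance
$$e^J\exp\!\Big(-\frac{\ell}{400n^4\Lambda^8}\Big)\le\frac1{20JR}$$
of $\nu_j$. We may thus couple all endpoints with independent exact samples, with failure probability at most $1/20$. For exact samples, Hoeffding's inequality and a union bound show that, with probability at least $19/20$,
$$|\log(\widehat q_j/q_j)|\le\frac\varepsilon{10J}\quad\text{for every }j.$$

**Estimated density values.** Use Proposition 1 with tolerance $\xi/(Cn\Lambda)$. Each estimated support value and curvature matrix then lies between $1\pm C\xi/(C'n)$ times its true value, where $C'$ can be made as large as needed by tightening the tolerance by a constant factor. By monotonicity of $D$, we may arrange that the density changes by relative error at most $\xi/4$.

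After a common rescaling, Proposition 2 applies with $m=n-1$ and $\beta=4\Lambda^2$. Run it with tolerance $\xi/4$. If an estimated matrix falls outside the admissible range, return an arbitrary positive value instead. Each density evaluation then takes polynomial time and has relative error at most $\xi$ with probability at least $1-\xi$.

Couple this algorithm with the exact-density version, using the same proposals and the same uniform variables for acceptance. While the two agree, the next decision differs with probability $O(\xi)$. There are $O(JR\ell)$ evaluations. By the choice of $\xi$, with probability at least $19/20$ all trajectories agree and the two outputs differ by a factor of at most $e^{\varepsilon/10}$.

**Conclusion.** With probability at least $17/20$, the output is within a factor $e^{\varepsilon/5}$ of $V(L_1,\dots,L_n)$. By Proposition 1 and monotonicity,
$$1\le\frac{V(L_1,\dots,L_n)}{V(K_1,\dots,K_n)}\le(1+3\gamma)^n\le e^{\varepsilon/10}.$$
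Since $e^{-\varepsilon/5}\ge1-\varepsilon$ and $e^{3\varepsilon/10}\le1+\varepsilon$, the output has the required accuracy. The quantities $\Lambda$, $J$, $R$, $\ell$ and $1/\xi$ are all polynomial in $n$, $\kappa$ and $1/\varepsilon$, and so is the running time. ∎
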